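# Quasi-isometric embeddings of mapping class groups and the Euler characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the absolute value of the Euler characteristic of a surface of genus at least two cannot decrease under a quasi-isometric embedding of mapping class groups. The rank of the target is unrestricted. It follows that, for $2\le g\le g'$, the group $\mathrm{MCG}(S_{g,p})$ quasi-isometrically embeds in $\mathrm{MCG}(S_{g',p'})$ if and only if $2g+p\le 2g'+p'$. We also determine which braid groups quasi-isometrically embed in the mapping class group of a closed surface.

The obstruction is a new invariant, the *branching rank*, which is monotone under quasi-isometric embeddings. For a mapping class group it is one more than the homotopy dimension of the curve complex. We bound it in any hierarchically hyperbolic space by combining the cubulation of hulls with a fixed point argument.

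## Introduction

A quasi-isometric embedding cannot decrease the maximal dimension of a quasiflat. For the mapping class group of the surface $S=S_{g,p}$, of genus $g$ with $p$ punctures, Behrstock–Minsky and Hamenstädt showed that this *rank* is $\xi(S)=3g-3+p$ [BM, Ham]. It is natural to ask what else such an embedding remembers about the surfaces. The classification of quasi-isometric embeddings between mapping class groups was posed by Rafi–Schleimer [RS, Problem 1.2].

When the ranks agree and are at least four, Bowditch proved that the surfaces are homeomorphic and the embedding is close to an isometry [Bo]. His proof rests on the rigidity of top-dimensional flats. Behrstock–Hagen–Sisto later showed that every top-dimensional quasiflat is close to a finite union of standard orthants [BHS21]. This rigidity disappears as soon as the target has larger rank: the graph of any Lipschitz function $\mathbb R^n\to\mathbb R$ is a quasiflat in $\mathbb R^{n+1}$.

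In this paper we give an obstruction that applies whatever the difference in rank. It is sharp whenever the source has genus at least two and the genus does not decrease. Unless stated otherwise, surfaces are connected and oriented, with $\chi<0$ and $\xi\geq1$.

### Embeddings between mapping class groups

**Theorem A (Euler characteristic is monotone).** *Let $S=S_{g,p}$ and $S'=S_{g',p'}$, with $g\ge2$. If $\mathrm{MCG}(S)$ quasi-isometrically embeds in $\mathrm{MCG}(S')$, then $|\chi(S)|\le|\chi(S')|$. When $g\le g'$ the converse holds, so an embedding exists if and only if*
$$2g+p\le 2g'+p'.$$

The embeddings in the converse are known ones, coming from subsurfaces and from Mosher's section of the Birman exact sequence. The new statement is that these account for all pairs of surfaces in this range.

Besides rank and Bowditch's theorem, the obstruction previously available was the virtual cohomological dimension [Har, Sa]. Hagen–Sisto recently computed the largest number of free groups whose product coarsely embeds in $\mathrm{MCG}(S)$ [HS], but that number depends only on $\xi(S)$. For example, these results do not decide whether $\mathrm{MCG}(S_{2,p})$ quasi-isometrically embeds in $\mathrm{MCG}(S_{g,0})$ when $2g-4<p<3g-6$. By Theorem A, it does not.

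**Corollary B (Braid groups and punctured spheres).** *Let $g\ge2$.*

1. *For $n\ge3$, the braid group $B_n$ quasi-isometrically embeds in $\mathrm{MCG}(S_{g,0})$ if and only if $n\le 2g$.*
2. *For $n\ge4$, the group $\mathrm{MCG}(S_{0,n})$ quasi-isometrically embeds in $\mathrm{MCG}(S_{g,0})$ if and only if $n\le 2g+2$.*

Thus the hyperelliptic embedding is optimal among all quasi-isometric embeddings, although it raises the rank by $g-2$.

These statements have algebraic counterparts due to Katayama–Kuno. For injective homomorphisms defined on finite-index subgroups, they proved the inequality of Theorem A when $g,g'\ge2$, proved the analogue of Corollary B(2), and treated braid groups [KK1, KK2]. Their proofs use right-angled Artin subgroups and chains of curves, and so depend on having a homomorphism.

### Branching rank

The *branching rank* $\operatorname{br}(X)$ of a metric space $X$ is introduced in Definition 2.2. Informally, it counts the dimensions in which unions of orthants in $X$ can branch arbitrarily much, with bounded multiplicative distortion. A product of $k$ non-abelian free groups with $\mathbb Z^n$ has branching rank $k$. Like the hyperbolic dimension of Buyalo–Schroeder [BS], it is designed to disregard Euclidean directions.

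Put
$$w(S)=\begin{cases}|\chi(S)|-1& g=0,\\ |\chi(S)|& g\ge1,\ p\ge1,\\ |\chi(S)|+1& p=0.\end{cases}$$
By Harer's theorem, the curve complex of $S$ is homotopy equivalent to a wedge of spheres of dimension $w(S)-1$.

**Theorem C (Branching rank of mapping class groups).** *For every $S$ and every $n\ge0$,*
$$\operatorname{br}(\mathrm{MCG}(S)\times\mathbb R^n)=w(S).$$
*In particular, if $\mathrm{MCG}(S)$ quasi-isometrically embeds in $\mathrm{MCG}(S')\times\mathbb R^n$, then $w(S)\le w(S')$.*

Harer's formula for the virtual cohomological dimension reads $\operatorname{vcd}+w=2\xi$. Both summands are now known to be monotone, which gives a quantitative counterpart to Bowditch's theorem.

**Corollary D (Stability of the genus).** *If $\mathrm{MCG}(S)$ quasi-isometrically embeds in $\mathrm{MCG}(S')$, then the genera of $S$ and $S'$ differ by at most $\xi(S')-\xi(S)+2$.*

The upper bound in Theorem C is a case of a result about hierarchically hyperbolic spaces (HHSs). A simplicial complex is *$d$-Leray* if its finite full subcomplexes have no reduced homology in degrees $\ge d$. We use $\mathbb F_2$ coefficients throughout.

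Let $(Y,\mathfrak S)$ be an HHS. Choose a partition $\mathfrak S=\mathfrak S_0\sqcup\mathfrak S_1\sqcup\mathfrak S_2$ such that the hyperbolic spaces $\mathcal CU$ are uniformly bounded for $U\in\mathfrak S_0$, and uniformly quasi-isometric to intervals of $\mathbb R$ for $U\in\mathfrak S_1$. The *orthogonality complex* $\Omega(Y)$ has one vertex for each $U\in\mathfrak S_1$ and countably infinitely many for each $U\in\mathfrak S_2$. Its simplices are the sets of vertices with pairwise orthogonal domains.

**Theorem E (Upper bounds for HHSs).** *Let $Y$ be an HHS.*

1. *If $\Omega(Y)$ is $d$-Leray, then $\operatorname{br}(Y)\le d$.*
2. *If all vertex links of $\Omega(Y)$ are $d$-Leray, and $X\times\mathbb R$ quasi-isometrically embeds in $Y$, then $\operatorname{br}(X)\le d$.*

The method also applies to right-angled Artin groups.

**Corollary F (Right-angled Artin groups).** *Let $\Gamma$ be a finite flag complex. If $\Gamma$ is $d$-Leray, then $\operatorname{br}(A_\Gamma)\le d$. If $\Gamma$ has a full subcomplex of dimension $k-1$ with nonzero reduced homology in that degree, then $\operatorname{br}(A_\Gamma)\ge k$.*

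For instance, suppose $\Gamma$ triangulates a closed $(k-1)$-manifold, $k\geq2$. Then $A_\Gamma$ does not quasi-isometrically embed in $A_\Lambda$ for any $(k-1)$-Leray complex $\Lambda$, whatever its dimension. The case $k=2$ is closely related to the coarse separation results of Bensaid–Genevois–Tessera [BGT]. Much finer information is available in equal dimension, by work of Bader–Bensaid–Petyt [BBP1, BBP2].

Our results concern the existence of embeddings and do not classify the maps. They also leave open some borderline pairs with source of genus at most one (Remark 5.2), and the following.

**Problem G.** *For $g>g'$, what is the least $p'$, if any, such that $\mathrm{MCG}(S_{g,p})$ quasi-isometrically embeds in $\mathrm{MCG}(S_{g',p'})$? Does Theorem A hold for coarse embeddings?*

### Sketch of the proof

In genus at most one, the curve complex has a nonzero top-dimensional cycle. Twisting pieces of this cycle produces homological copies of the join $J$ of $k=w(S)$ arbitrarily large finite sets. The corresponding Dehn twist orthants are embedded with uniform multiplicative distortion. This gives the lower bound, and other surfaces reduce to this case.

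Suppose such a union of orthants embeds in an HHS whose orthogonality complex is $d$-Leray, with $d<k$. We approximate a large piece of the image by a CAT(0) cube complex $Q$, using [BHS21]. The complex $Q$ is covered by boxes that we call *hubs*. In a mapping class group, these are essentially pieces of Dehn twist flats.

A hub has Euclidean size, so it can come near only boundedly many branches of $J$. Deleting those branches leaves a complex whose reduced homology is concentrated in degree $k-1$. The Leray condition then allows us to map $Q$ back to $J$, at the level of chains, so that each cube avoids the branches near its own hub. The composite $Q\to J\to Q$ has no fixed cell, contradicting the Hopf trace formula.

### Outline

Section 1 collects the results we quote. Section 2 defines branching rank and proves the lower bound. Section 3 contains the fixed point argument, and Section 4 uses it to prove Theorem E. Sections 5 and 6 treat mapping class groups and right-angled Artin groups.

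## 1. Background

### 1.1. Leray complexes

Simplicial chain complexes are augmented, with the empty simplex in degree $-1$. Chain maps send the empty simplex to itself. Posets are identified with their order complexes.

The following criterion is well known for finite complexes [KM, Proposition 3.1]. We need it for infinite ones.

**Lemma 1.1.** *Let $\Omega$ be a finite-dimensional complex and let $d\geq0$. Suppose that $\tilde H_i(\operatorname{lk}\sigma)=0$ for all $i\ge d$ and all simplices $\sigma$, including the empty one. Then $\Omega$ is $d$-Leray.*

*Proof.* By induction on dimension, vertex links are $d$-Leray. If $F$ is a finite full subcomplex and $v$ is a vertex of $F$, there is an exact sequence
$$\tilde H_i(\operatorname{lk}_F v)\to\tilde H_i(F-v)\to\tilde H_i(F).$$
The first term vanishes for $i\ge d$. Hence inclusions of finite full subcomplexes are injective on homology in these degrees. Passing to the direct limit, $\tilde H_i(F)$ injects into $\tilde H_i(\Omega)=0$. ∎

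### 1.2. Surfaces

The simplices of the curve complex $\mathcal C(S)$ are the multicurves in $S$. When discussing its topology we keep this convention in low complexity, so $\mathcal C(S)$ is discrete if $\xi(S)=1$ and empty for a pair of pants.

**Theorem 1.2** ([Har]; see also [BBM]). *The complex $\mathcal C(S)$ is homotopy equivalent to a nontrivial wedge of spheres of dimension $w(S)-1$. Moreover, $\operatorname{vcd}\mathrm{MCG}(S)=2\xi(S)-w(S)$.*

For a pair of pants, $w=0$, and we regard the empty complex as a $(-1)$-sphere. We use three known families of embeddings.

**Theorem 1.3.** *The following quasi-isometrically embed in the indicated groups.*

1. *$\mathbb R^{|\sigma|}\times\prod_i\mathrm{MCG}(S_i)$ in $\mathrm{MCG}(S)$, where $\sigma$ is a multicurve with complementary components $S_i$* [MM, BM].
2. *$\mathrm{MCG}(S_{g,0})$ in $\mathrm{MCG}(S_{g,1})$, for $g\ge2$* [Mo].
3. *$\mathrm{MCG}(S_{0,2g+2})$ in $\mathrm{MCG}(S_{g,0})$, for $g\ge2$* [RS].

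The group $\mathrm{MCG}(S)$ is an HHS [BHS19, Section 11]. The domains with unbounded hyperbolic space are the essential annuli and the connected essential subsurfaces of positive complexity. The other domains have uniformly bounded hyperbolic spaces, and annuli have uniform quasi-lines. Orthogonality is disjointness; in particular, a subsurface is orthogonal to its boundary annuli.

### 1.3. Hulls

Fix an HHS $Y$ and a sufficiently large $\theta$. The *hull* $H_\theta(A)$ of $A\subseteq Y$ consists of the points whose projection to each $\mathcal CU$ is $\theta$-close to a geodesic between points of $\pi_U(A)$. We need the following facts from [BHS19].

- There is $K_1$ such that every hull is a $(K_1,K_1)$-coarsely Lipschitz retract of $Y$ (Proposition 6.3).
- $Y$ has a coarse median $\mu$, and $\mu(x,y,z)\in H_\theta(\{x,y\})$ (Section 7).
- Sets of pairwise orthogonal domains have cardinality at most some $\nu$ (Lemma 2.1).

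**Theorem 1.4 (Cubulation of hulls;** [BHS21, Theorem 2.1 and its construction, Lemma 2.12]**).** *For each $r$ and all sufficiently large $M$, there is $C$ as follows. For every $A\subseteq Y$ with $|A|\le r$, there are a finite CAT(0) cube complex $Q$ and a $C$-quasimedian $(C,C)$-quasi-isometry $\mathfrak p\colon Q\to H_\theta(A)$, with these properties.*

1. *$Q$ is the convex hull of at most $r$ vertices.*
2. *$Q$ is dual to a collection of walls in $H_\theta(A)$, each belonging to a domain $U$ with $\operatorname{diam}\pi_U(A)\ge M$. For each such $U$ there is a tree $T_U\subseteq\mathcal CU$ with leaves in $\pi_U(A)$, whose metric agrees with that of $\mathcal CU$ up to an additive error depending only on $r$ and $Y$. A wall is obtained by cutting $T_U$ at a point of valence two, at distance at least $M$ from $\pi_U(A)$, and pulling back the bipartition under the projection $H_\theta(A)\to T_U$.*
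3. *Two hyperplanes cross if and only if their domains are orthogonal.*

In particular, $\dim Q\le\nu$. An interval in a CAT(0) cube complex of dimension at most $\nu$ embeds isometrically in $(\mathbb Z^\nu,\ell^1)$ [BCGNW]. So the case $r=2$ shows that hulls of pairs of points admit uniform quasi-isometric embeddings in $\mathbb Z^\nu$.

## 2. Branching rank and Dehn twist fans

Let $J^k_m$ be the join of $k$ discrete sets of cardinality $m$. Its vertices are the pairs $(i,n)$ with $1\le i\le k$ and $1\le n\le m$. A simplex contains at most one vertex with each first coordinate.

**Definition 2.1 (Domination).** A finite simplicial complex $L$ of dimension at most $k-1$ *dominates* $J^k_m$ if there are a chain map and a function
$$\varphi\colon C_*(J^k_m)\to C_*(L),\qquad \lambda\colon L^{(0)}\to (J^k_m)^{(0)},$$
such that $\lambda(a)\in\tau$ whenever $\tau$ is a simplex and $a$ is a vertex in the support of $\varphi(\tau)$.

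The *fan* over $L$ is the union of orthants
$$\operatorname{Fan}(L)=\{x\in[0,\infty)^{L^{(0)}}:\operatorname{supp}x\text{ is empty or a simplex of }L\}.$$
We give it the metric induced by the $\ell^1$ norm $|\cdot|$.

**Definition 2.2 (Branching rank).** An integer $k\ge1$ is *admissible* for $X$ if there is $K$ with the following property. For every $m$, there are a complex $L$ dominating $J^k_m$, a constant $C$, and a $(K,C)$-quasi-isometric embedding $\operatorname{Fan}(L)\to X$. The *branching rank* $\operatorname{br}(X)$ is the supremum of the admissible integers, or $0$ if there are none.

The additive constant may depend on $m$, but the multiplicative constant may not. Composing embeddings shows that $\operatorname{br}(X)\le\operatorname{br}(Y)$ whenever $X$ quasi-isometrically embeds in $Y$.

**Lemma 2.3 (Twist fans).** *There is $K=K(S)$ such that, for each finite subcomplex $L\subseteq\mathcal C(S)$, the map*
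$$x\mapsto T^x=\prod_a T_a^{\lfloor x_a\rfloor}$$
*is a $(K,C)$-quasi-isometric embedding $\operatorname{Fan}(L)\to\mathrm{MCG}(S)$, for some $C=C(L)$. Here $T_a$ is the Dehn twist about $a$.*

*Proof.* We may restrict to integer points. Additive errors may depend on $L$.

There are finitely many orbits of multicurves. Conjugating each simplex of $L$ to a fixed representative shows that $T^x$ has word length at most $K|x|+O(1)$, with $K$ independent of $L$. If $z$ is the coordinatewise minimum of $x$ and $y$, then
$$d(T^x,T^y)\le d(1,T^{x-z})+d(1,T^{y-z})\le K|x-y|+O(1).$$

For the lower bound, fix a marking $\mathfrak m$ and a vertex $a$ of $L$. Coarsely identify the annular complex of $a$ with $\mathbb Z$, so that $T_a$ acts by the unit translation. We claim that $T^x\mathfrak m$ projects to $x_a+O(1)$.

If $a$ crosses no curve of $\operatorname{supp}x$, this holds because multitwists about other curves disjoint from $a$ move the projection a bounded amount. If $a$ crosses some $b\in\operatorname{supp}x$, then $x_a=0$. In that case the intersection number of $T^x\mathfrak m$ with $b$ is independent of $x$, so the projection is boundedly close to that of $b$. This proves the claim.

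Now keep only these annuli in the Masur–Minsky distance formula [MM]. We obtain $d(T^x,T^y)\ge|x-y|/K-O(1)$, after enlarging $K$ in terms of $S$ alone. ∎

The next construction cuts a cycle into pieces around one simplex and twists them independently. Compare the decomposition of flag pseudomanifolds in [At] and the doubling construction of Kim–Koberda [KiK].

**Proposition 2.4.** *Suppose that $S$ has genus at most one, and let $k=w(S)=\xi(S)$. For every $m$, some finite subcomplex of $\mathcal C(S)$ dominates $J^k_m$. Hence $\operatorname{br}(\mathrm{MCG}(S))\ge w(S)$.*

*Proof.* The complex $\mathcal C(S)$ has dimension $k-1$, and Theorem 1.2 provides a nonzero $(k-1)$-cycle $z$. Choose a simplex $\sigma=\{a_1,\dots,a_k\}$ occurring in $z$. It is a pants decomposition.

**Decomposing the cycle:** Sort the simplices of $z$ by their intersections with $\sigma$, and write
$$z=\sum_{I\subseteq\{1,\dots,k\}}\{a_i:i\notin I\}*y_I.$$
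Here $y_I$ is a chain of degree $|I|-1$ with no vertex in $\sigma$, and $y_\emptyset$ is the empty simplex. Sorting the terms of $\partial z=0$ in the same way gives
$$\partial y_I=\sum_{i\in I}y_{I-\{i\}}.\tag{2.1}$$
Each vertex of $y_I$ is disjoint from $a_i$ for $i\notin I$. Since $\sigma$ is a pants decomposition, that vertex crosses $a_i$ for some $i\in I$.

**Defining $\varphi$:** Fix a large integer $\ell$. For $\tau=\{(i,n_i):i\in I\}$, put
$$\varphi(\tau)=\Big(\prod_{i\in I}T_{a_i}^{\ell n_i}\Big)\,y_I.$$
The twists commute, and $T_{a_i}$ fixes $y_{I-\{i\}}$. So (2.1) shows that $\varphi$ is a chain map. Let $L$ be the union of the supports of the chains $\varphi(\tau)$.

**Defining $\lambda$:** Let $v$ be a vertex in the support of $\varphi(\tau)$, obtained by twisting a vertex $u$ of $y_I$. Let $i$ be least such that $v$ crosses $a_i$. Twisting preserves intersection numbers with the curves of $\sigma$, so $i\in I$. Set $\lambda(v)=(i,n_i)$.

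We must check that $v$ determines $n_i$. In Dehn–Thurston coordinates for $\sigma$, the twist $T_{a_i}$ adds the intersection number with $a_i$ to the $i$th twisting coordinate and leaves the other coordinates unchanged. Thus $n_i$ is determined by $v$, provided $\ell$ exceeds all differences between twisting coordinates of vertices of $z$.

Hence $L$ dominates $J^k_m$. The last assertion follows from Lemma 2.3. ∎

## 3. Hubs in labelled cube complexes

Fix a flag complex $\Omega$.

**Definition 3.1 (Labelling, hub).** An *$\Omega$-labelling* of a CAT(0) cube complex $Q$ assigns a vertex of $\Omega$ to each hyperplane, and hence to each edge, so that the following hold.

- **(L1)** Two distinct edges with a common endpoint span a square if and only if their labels are adjacent in $\Omega$.
- **(L2)** At each vertex, at most two edges have any given label.

For a vertex $x$ of $Q$, let $\Omega_x$ be the full subcomplex of $\Omega$ spanned by the labels of the edges at $x$. Let $\sigma$ be a simplex of $\Omega_x$, possibly empty. The *hub* $B(x,\sigma)$ is the largest connected subcomplex containing $x$ whose edges have labels in $\sigma$.

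From now on $Q$ is finite. Let $\Pi$ be the set of hubs, ordered by inclusion. The vertices of $Q$ are the minimal hubs.

**Lemma 3.2.** *Let $B=B(x,\sigma)$.*

1. *$B$ is convex and is a product of nontrivial paths, one for each label in $\sigma$. In particular, it is the interval between two opposite corners.*
2. *$\Pi_{>B}$ is isomorphic to the poset of nonempty simplices of the link of $\sigma$ in $\Omega_x$.*
3. *Each cube $c$ lies in a smallest hub $\beta(c)$, and $\beta$ preserves inclusion.*

*Proof.* The hub $B$ contains every cube spanned by its edges at a vertex. It is therefore locally convex, and hence convex. If $\sigma=\{b\}$, then $B$ is a graph by (L1), and so is a path by (L2).

In general, choose $b\in\sigma$, and let $B_0=B(x,\sigma-\{b\})$. Suppose an edge labelled $b$ meets $B_0$. By (L1), it can be pushed across a square along each successive edge of $B_0$. Thus $B_0$ lies in the carrier of the dual hyperplane, and spans a product $B_0\times[0,1]$. Pushing in the reverse direction shows that the opposite face is again a hub with label set $\sigma-\{b\}$.

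Repeat this along the path $B(x,\{b\})$. Every edge labelled $b$ that meets one of the resulting copies of $B_0$ can be pushed to that path. So $B=B_0\times B(x,\{b\})$, and (1) follows by induction.

By (1), every label of a hub occurs at each of its vertices. Hence the hubs containing $x$ are exactly the $B(x,\sigma')$ with $\sigma'$ a simplex of $\Omega_x$, and inclusion of these hubs is inclusion of simplices. This gives (2). For (3), take $\beta(c)=B(x,\sigma_c)$, where $x$ is a vertex of $c$ and $\sigma_c$ is the set of labels of its edges. ∎

Since $\Omega$ is flag, the link in (2) is a full subcomplex of $\Omega$. If $B$ is not a vertex, it is also a full subcomplex of a vertex link of $\Omega$.

The next proposition is the topological step. It is in the spirit of the overlap and central point theorems of Gromov and Karasev [Gr, Ka]. The induction over upper links parallels Bestvina's dimension reduction for Coxeter groups [Be]. We write $\operatorname{sd}Q$ for the barycentric subdivision.

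**Proposition 3.3 (Some hub cannot be avoided).** *Let $D$ be a simplicial complex, with a subcomplex $D(B)$ for each hub $B$. Suppose that:*

1. *$D(B')\subseteq D(B)$ whenever $B\subseteq B'$;*
2. *for each $B$ and each $i\geq -1$, either $\tilde H_i(\Pi_{>B})=0$ or $\tilde H_i(D(B))=0$.*

*Then, for every chain map $\Phi\colon C_*(D)\to C_*(\operatorname{sd}Q)$, there are a hub $B$ and a simplex of $D(B)$ whose image has support meeting $B$.*

*Proof.* **Mapping back to $D$:** We construct a chain map $\psi\colon C_*(\Pi)\to C_*(D)$ with
$$\psi(C_*(\Pi_{\ge B}))\subseteq C_*(D(B))\qquad\text{for every }B.$$
We treat larger hubs first. Suppose $\psi$ has been defined on $\Pi_{>B}$. By (1), it maps $C_*(\Pi_{>B})$ into $C_*(D(B))$. By (2), this restriction is zero on reduced homology. As we work over a field, it is null-homotopic: there is a linear map $H$ of degree one, with values in $C_*(D(B))$, such that $\psi=\partial H+H\partial$ on $C_*(\Pi_{>B})$.

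The simplices with least element $B$ are the cones $B*s$, where $s$ is a possibly empty simplex of $\Pi_{>B}$. Setting $\psi(B*s)=H(s)$ extends $\psi$ as required.

**Taking the trace:** The map $\beta$ induces a simplicial map $\operatorname{sd}Q\to\Pi$. Consider the chain map
$$\Theta=\Phi\circ\psi\circ\beta_\#\colon C_*(\operatorname{sd}Q)\to C_*(\operatorname{sd}Q),$$
and suppose that the conclusion fails.

Let $s=(c_0\subsetneq\dots\subsetneq c_i)$ be a nonempty simplex of $\operatorname{sd}Q$. Then $\psi\beta_\#(s)$ is a chain in $D(\beta(c_0))$. So the support of $\Theta(s)$ misses $\beta(c_0)$. But $s$ contains the barycenter of $c_0$, which lies in $\beta(c_0)$. Hence $s$ does not occur in $\Theta(s)$.

Thus $\Theta$ has trace $0$ in every nonnegative degree, and trace $1$ in degree $-1$. Since $Q$ is contractible, the Hopf trace formula says that these traces sum to $0$ in $\mathbb F_2$. This is a contradiction. ∎

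## 4. Upper bounds on branching rank

### 4.1. Cubical models

The constants in Theorem 1.4 deteriorate as $r$ grows. The next definition isolates the features that stay uniform.

**Definition 4.1.** A metric space $Y$ is *modelled on $\Omega$* if there are constants $K_0$, $\nu$ and $C_1,C_2,\dots$ as follows. For every nonempty $A\subseteq Y$ with $|A|\le r$, there are a finite $\Omega$-labelled CAT(0) cube complex $Q$ and $(C_r,C_r)$-coarsely Lipschitz maps
$$\mathfrak p\colon Q^{(0)}\to Y,\qquad\mathfrak q\colon Y\to Q^{(0)},$$
such that:

- **(M1)** $d(y,\mathfrak p\mathfrak q(y))\le K_0\,d(y,A)+C_r$ for all $y\in Y$;
- **(M2)** for each hub $B$, the set $\mathfrak p(B^{(0)})$ lies in the $C_r$-neighborhood of a subset of $Y$ admitting a $(K_0,K_0)$-quasi-isometric embedding in $\mathbb Z^\nu$.

If $Y$ is modelled on $\Omega$, then $Y\times\mathbb R$ is modelled on the cone over $\Omega$: multiply $Q$ by a path, and label the new hyperplanes by the cone vertex. A cone over a $d$-Leray complex is $d$-Leray.

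**Proposition 4.2.** *Every HHS $Y$ is modelled on $\Omega(Y)$.*

*Proof.* Given $r$ and $A$, apply Theorem 1.4 with $M$ large in terms of $r$ and $Y$. Then no wall belongs to a domain in $\mathfrak S_0$. Label a hyperplane with domain $U\in\mathfrak S_1$ by $U$. Label the hyperplanes with domain $U\in\mathfrak S_2$ by distinct copies of $U$.

**The labelling axioms:** Edges at a vertex span a square exactly when their hyperplanes cross. So (L1) follows from Theorem 1.4(3).

If (L2) fails, three edges at a vertex have the same label $U\in\mathfrak S_1$. None of the three hyperplanes separates the other two. Hence none of the three corresponding points of $T_U$ lies between the other two. They therefore lie on different legs of a tripod. Extending the legs to leaves gives a tripod in $T_U$ with all legs of length at least $M$.

But $T_U$ quasi-isometrically embeds in $\mathbb R$, with constants independent of $M$. The image of one endpoint of the tripod lies between the images of the other two. That endpoint is then boundedly close to the path joining the other two, which is impossible for large $M$.

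**The metric axioms:** Let $\mathfrak r\colon Y\to H_\theta(A)$ be the retraction from Section 1.3. Let $\mathfrak q$ be $\mathfrak r$ followed by a quasi-inverse of $\mathfrak p$. Since $\mathfrak r$ fixes $A$,
$$d(y,\mathfrak r(y))\le(K_1+1)\,d(y,A)+K_1,$$
and (M1) follows.

By Lemma 3.2, a hub $B$ is the interval between two vertices $u,v$. As $\mathfrak p$ is quasimedian, the image of a vertex $z\in B$ is $C$-close to
$$\mu(\mathfrak p u,\mathfrak p v,\mathfrak p z)\in H_\theta(\{\mathfrak p u,\mathfrak p v\}).$$
Hulls of pairs embed in $\mathbb Z^\nu$ with constants independent of $r$. This proves (M2). ∎

### 4.2. The obstruction

Theorem E follows from Proposition 4.2 and the next result.

**Theorem 4.3.** *Let $Y$ be modelled on $\Omega$, and let $d\ge0$.*

1. *If $\Omega$ is $d$-Leray, then $\operatorname{br}(Y)\le d$.*
2. *If all vertex links of $\Omega$ are $d$-Leray, and $X\times\mathbb R$ quasi-isometrically embeds in $Y$, then $\operatorname{br}(X)\le d$.*

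*Proof.* Suppose that some $k>d$ is admissible, for $Y$ in case (1) or for $X$ in case (2). Let $I=\{0\}$ in case (1) and $I=\mathbb R$ in case (2). There is then $K\ge1$ such that, for every $m$, some $L$ dominating $J^k_m$ admits a $(K,C)$-quasi-isometric embedding
$$f\colon\operatorname{Fan}(L)\times I\to Y.$$
We use the sum metric on the product.

**Choosing constants:** Put $\eta=1/(10kK)$. Volume comparison in $\mathbb Z^\nu$ provides $N=N(k,K,K_0,\nu)$ with the following property, for all large $R$.

> $(*)$ If a set admits a $(K_0,K_0)$-quasi-isometric embedding in $\mathbb Z^\nu$, then any $\frac{R}{2kK}$-separated subset of diameter at most $4KR$ has at most $N$ points.

Now fix $m>kN$ and put $J=J^k_m$. Fix the corresponding $L,\varphi,\lambda,f$ and $C$. Define
$$Z_R=\{(x,t):|x|\le R,\ t\in I\cap[0,R]\},\qquad \Sigma_R=\{(x,t)\in Z_R:|x|=R\}.$$
Choose $\delta>0$ with $K_0K\delta\le\eta/2$, and a finite $\delta$-dense subset $A_1\subseteq Z_1$. Finally, let $R$ be large. Below, $O(1)$ denotes a quantity bounded independently of $R$ and of the hub under consideration.

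**Approximating the image:** Apply Definition 4.1 to $A=f(RA_1)$, whose cardinality is bounded independently of $R$. We obtain $Q,\mathfrak p,\mathfrak q$. Put $h=\mathfrak q\circ f$. By (M1),
$$d(f(z),\mathfrak p h(z))\le\tfrac12\eta R+O(1)\qquad(z\in Z_R).\tag{4.1}$$
Say that $z\in Z_R$ is *near* a hub $B$ if $d(f(z),\mathfrak p(B^{(0)}))\le\eta R$.

The space $Z_R$ is a finite polyhedral complex. Triangulate it with simplices of diameter at most $1$, compatibly with its cells and, in case (2), with the level $t=R/2$. For a simplex $s$, let $Q_s$ be the convex hull of the images under $h$ of its vertices. There are at most $k+2$ of these images, and they are at pairwise distance $O(1)$. Each hyperplane crossing $Q_s$ separates two of them, so $\operatorname{diam}Q_s=O(1)$.

The complexes $Q_s$ are contractible and increase with $s$. The acyclic carrier theorem gives a chain map
$$h_\#\colon C_*(Z_R)\to C_*(\operatorname{sd}Q)$$
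with $h_\#(s)$ supported in $Q_s$. If $Q_s$ meets $B$, then (4.1) shows that every point of $s$ is near $B$, once $R$ is large. Consequently:

> $(**)$ If no point of the support of a chain is near $B$, then its image under $h_\#$ has support disjoint from $B$.

**A hub is near few branches:** Call a vertex $a$ of $L$ *heavy for $B$* if $x_a\ge R/k$ for some $(x,t)\in\Sigma_R$ near $B$. Put
$$P(B)=\{\lambda(a):a\text{ is heavy for }B\}.$$
Then $P(B)\subseteq P(B')$ when $B\subseteq B'$. We claim that $|P(B)|<m$.

Consider an $R/k$-separated set of points of $\Sigma_R$ near $B$. Their images under $f$ are $(R/(kK)-C)$-separated, and have diameter at most $3KR+C$. Moving each image by at most $\eta R+O(1)$ places it in the set provided by (M2). For large $R$, the moved points are $R/(2kK)$-separated and have diameter at most $4KR$. By $(*)$, there are at most $N$ of them.

Take a maximal such separated set. Every $(x,t)\in\Sigma_R$ near $B$ is at distance less than $R/k$ from some member $(x',t')$. If $x_a\ge R/k$, then $x'_a>0$. Each $x'$ has at most $k$ nonzero coordinates, so at most $kN<m$ vertices are heavy for $B$. This proves the claim.

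Let $J_B$ be the full subcomplex of $J$ obtained by deleting $P(B)$. It is a join of $k$ nonempty discrete sets, so
$$\tilde H_i(J_B)=0\qquad\text{for }i\ne k-1.\tag{4.2}$$

Let $\tau$ be a simplex of $J_B$, and let $\rho$ be a simplex occurring in $\varphi(\tau)$. We observe:

> $(***)$ No point $(x,t)\in\Sigma_R$ with $\operatorname{supp}x\subseteq\rho$ is near $B$.

Indeed, $x_a\ge R/k$ for some $a\in\rho$. If the point were near $B$, then $\lambda(a)$ would belong to both $P(B)$ and $\tau$.

**Conclusion in case (1):** Identify $L$ with $\Sigma_R$. Let $D=J$ and $D(B)=J_B$. Let $\Phi$ be the composite of $\varphi$, subdivision, and $h_\#$.

The subcomplexes $D(B)$ decrease as $B$ increases. By Lemma 3.2 and the Leray hypothesis, $\Pi_{>B}$ has no reduced homology in degree $k-1\ge d$. Together with (4.2), this verifies the hypotheses of Proposition 3.3. By $(**)$ and $(***)$, the image of every simplex of $D(B)$ misses $B$. This contradicts that proposition.

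**Conclusion in case (2):** The hypothesis now controls $\Pi_{>B}$ only when $B$ is not a vertex. We use the extra direction to handle vertices.

For $\epsilon\in\{0,1\}$, let $E_\epsilon=\{(x,\epsilon R):|x|\le R\}$. Identify $\Sigma_R\cup E_0\cup E_1$ with the suspension $L*\{s_0,s_1\}$, as follows. A simplex $\rho$ of $L$ corresponds to its copy in $\Sigma_R$ at level $R/2$. The simplex $\rho*s_\epsilon$ corresponds to the cylinder over $\rho$ between levels $R/2$ and $\epsilon R$, together with the cone over $\rho$ in $E_\epsilon$.

Let $D=J*\{s_0,s_1\}$. Extend $\varphi$ by $\varphi(\tau*s_\epsilon)=\varphi(\tau)*s_\epsilon$, and define $\Phi$ as before.

If $B$ is not a vertex, put $D(B)=J_B$. If $B$ is a vertex, then $\mathfrak p(B)$ is one point. The sets $f(E_0)$ and $f(E_1)$ are at distance at least $R/K-C>2\eta R$. So there is $\epsilon$ such that no point of $E_\epsilon$ is near $B$. Put $D(B)=J_B*s_\epsilon$, which is contractible.

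These subcomplexes still decrease, because vertices are minimal hubs. The homological hypothesis of Proposition 3.3 holds for vertices by contractibility. For the other hubs, it holds by (4.2) and the assumption on links. Finally, $(**)$, $(***)$ and the choice of $\epsilon$ show that the image of every simplex of $D(B)$ misses $B$. This is again a contradiction. ∎

## 5. Mapping class groups

Let $\Omega(S)$ be the orthogonality complex of $\mathrm{MCG}(S)$. Here $\mathfrak S_1$ consists of the annuli, and $\mathfrak S_2$ of the connected subsurfaces of positive complexity.

**Proposition 5.1.** *The complex $\Omega(S)$ is $w(S)$-Leray, and its vertex links are $|\chi(S)|$-Leray.*

*Proof.* **The curve complex:** Let $\sigma$ be a nonempty multicurve with complementary components $S_i$. Its link in $\mathcal C(S)$ is the join of the $\mathcal C(S_i)$. By Theorem 1.2, its reduced homology is concentrated in degree $\sum_iw(S_i)-1$. Each $S_i$ has a puncture, so
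$$\sum_iw(S_i)\le\sum_i|\chi(S_i)|=|\chi(S)|.$$
By Lemma 1.1, vertex links of $\mathcal C(S)$ are $|\chi(S)|$-Leray.

If $S$ has positive genus, then $|\chi(S)|\le w(S)$. If $S$ is planar, then so is each $S_i$, and $\sum_iw(S_i)\le|\chi(S)|-1=w(S)$. In either case, Theorem 1.2 and Lemma 1.1 show that $\mathcal C(S)$ is $w(S)$-Leray.

**Replacing domains by curves:** It now suffices to show that every finite full subcomplex $F$ of $\Omega(S)$ is isomorphic to a full subcomplex of $\mathcal C(S)$. For the assertion about the link of a vertex, apply this to finite full subcomplexes containing that vertex.

Write $U_v$ for the domain of a vertex $v$ of $F$. If $U_v$ is an annulus, let $c_v$ be its core. Treat the remaining vertices one at a time. For such a vertex $v$, consider the curves already chosen, together with the boundary curves of all domains of $F$. Choose an essential nonperipheral curve $c_v\subset U_v$ crossing every one of these that has nonempty projection to $U_v$. This is possible because the curve graph of $U_v$ has infinite diameter.

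If $U_u\perp U_v$, then $c_u$ and $c_v$ are disjoint and distinct. Suppose that $u\ne v$ and the domains are not orthogonal. We show that the curves cross. This is clear for two annuli, so assume that $U_v$ is non-annular and $c_u$ was chosen first. It suffices to see that $c_u$ has nonempty projection to $U_v$.

This is immediate if $U_u$ is an annulus or is contained in $U_v$. Otherwise, some boundary curve of $U_v$ has nonempty projection to $U_u$. By construction, $c_u$ crosses that boundary curve, so it projects to $U_v$.

Thus $v\mapsto c_v$ is the required isomorphism. ∎

*Proof of Theorem C.* The upper bound follows from Propositions 4.2 and 5.1, Theorem 4.3(1), and the observation on products after Definition 4.1.

For genus at most one, the lower bound is Proposition 2.4. If $g\ge2$, cut $S$ along $g-1$ curves with connected complement. That complement is $S_{1,|\chi(S)|}$. By Theorem 1.3(1), there is a quasi-isometric embedding
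$$\mathrm{MCG}(S_{1,|\chi(S)|})\times\mathbb R\longrightarrow\mathrm{MCG}(S).\tag{5.1}$$
The first factor has branching rank at least $|\chi(S)|$. This gives the lower bound when $S$ is punctured. When $S$ is closed, use Theorem 1.3(3) and $w(S_{0,2g+2})=2g-1=w(S)$. ∎

Theorem E(2) and Proposition 5.1 also give the following, for any metric space $X$:
$$X\times\mathbb R\text{ quasi-isometrically embeds in }\mathrm{MCG}(S')\quad\Longrightarrow\quad\operatorname{br}(X)\le|\chi(S')|.\tag{5.2}$$

*Proof of Theorem A.* **Necessity:** Compose the given embedding with (5.1), and apply (5.2). This gives
$$|\chi(S)|=\operatorname{br}(\mathrm{MCG}(S_{1,|\chi(S)|}))\le|\chi(S')|.$$

**Sufficiency:** Suppose that $g\le g'$ and $2g+p\le2g'+p'$. We may assume $S\ne S'$. If $p=0$, then $2g+1\le2g'+p'$, so Theorem 1.3(2) allows us to replace $S$ by $S_{g,1}$. Hence assume $p\ge1$.

Cut $S'$ along $g'-g$ curves with connected complement. This gives $S_{g,p''}$, where $p''=p'+2(g'-g)\ge p$. If $p''>p$, cut along one more curve, bounding a disc with $p''-p+1$ punctures. The resulting multicurve has a complementary component homeomorphic to $S$. Now apply Theorem 1.3(1). ∎

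*Proof of Corollary B.* In (2), Theorem C gives $n-3\le2g-1$. The converse follows from Theorem 1.3(1) and (3).

For (1), recall that $B_n$ is quasi-isometric to $\mathrm{MCG}(S_{0,n+1})\times\mathbb R$. An embedding therefore gives $n-2\le2g-2$, by (5.2). Conversely, if $n\le2g$, then some curve in $S_{0,2g+2}$ has a complementary component $S_{0,n+1}$. Theorem 1.3(1) and (3) give the required embedding. ∎

*Proof of Corollary D.* Put $c=\xi(S')-\xi(S)$ and $e(S)=\xi(S)-w(S)$. Theorem C gives $e(S')-e(S)\le c$.

Finite virtual cohomological dimension is monotone under quasi-isometric embeddings [Sa, Theorem 1.2]. Since $\operatorname{vcd}=\xi+e$ by Theorem 1.2, we also have $e(S)-e(S')\le c$. Finally, $g-e(S)$ is $0$, $1$ or $2$, according to the three cases in the definition of $w$. ∎

**Remark 5.2.** Suppose that $g\le1$ and $g\le g'$. If $w(S)>w(S')$, there is no embedding, by Theorem C. If $w(S)<w(S')$, the cutting construction above, or Corollary B(2), provides one. Thus only pairs with $w(S)=w(S')$ can remain undecided.

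## 6. Right-angled Artin groups

*Proof of Corollary F.* **Upper bound:** Let $\tilde X_\Gamma$ be the universal cover of the Salvetti complex. Given a finite set of vertices, take $Q$ to be its convex hull, $\mathfrak p$ the inclusion, and $\mathfrak q$ the gate map. Labelling edges by generators gives a $\Gamma$-labelling, and each hub lies in a standard flat. So $A_\Gamma$ is modelled on $\Gamma$, and Theorem 4.3(1) applies.

**Lower bound:** Full subcomplexes give convex subgroups, so we may assume that $\Gamma$ has dimension $k-1$ and contains a nonzero $(k-1)$-cycle. Choose a simplex $\sigma=\{a_1,\dots,a_k\}$ of the cycle. It is a maximal simplex of $\Gamma$.

Repeat the construction in Proposition 2.4, with $\ell=1$, in the extension complex of [KiK]. Its vertices are the conjugates of generators, and its simplices are the commuting sets. Conjugation by $a_i$ replaces $T_{a_i}$, and failure to commute replaces crossing.

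The vertices of the resulting complex $L$ have the form $v=\gamma u\gamma^{-1}$, where $u\notin\sigma$ is a generator and $\gamma=\prod_i a_i^{n_i}$. The element $v$ determines $u$, and determines $n_i$ for each $a_i$ not adjacent to $u$. Thus $\lambda$ is well defined, and $L$ dominates $J^k_m$.

Map $x\in\operatorname{Fan}(L)$ to $\prod_v v^{\lfloor x_v\rfloor}$. To $v=\gamma u\gamma^{-1}$ associate the sequence of hyperplanes crossed by the ray $(\gamma u^n)_{n\ge0}$. This sequence depends only on $v$, and distinct vertices give disjoint sequences.

Each simplex of $L$ is obtained by conjugating a simplex of $\Gamma$ by one of finitely many elements $\gamma$. So, with a number of exceptions bounded in terms of $L$, the hyperplanes separating the image of $x$ from the identity are the first $\lfloor x_v\rfloor$ terms of each sequence. The map is therefore a $(1,C)$-quasi-isometric embedding, and $k$ is admissible. ∎
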